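\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)},itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}

\title[Index bounds for Calabi-Yau spaces]
{Optimal index bounds for fundamental groups of Calabi-Yau spaces}
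\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be an $n$-dimensional projective Calabi-Yau variety with klt
singularities. Fu-Guo-Song-Wang proved that $\pi_1(X_{\reg})$ is almost
abelian. We show that this group has a normal nilpotent subgroup of index
at most $(n+1)^{Cn}$, which is optimal apart from the absolute constant
$C$. When $X$ has no irreducible Calabi-Yau factor of odd dimension, we
also find an abelian subgroup of index at most $\exp(Cn\log^2(n+1))$. The
main step is an optimal bound for finite isometry groups of compact spaces
with nonnegative Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

Jordan's theorem says that a finite subgroup of $\mathrm{GL}_n(\C)$ has a
normal abelian subgroup of index bounded in terms of $n$. For large $n$
the best bound is $(n+1)!$, by work of Collins \cite{Collins} that relies
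on the classification of finite simple groups. The counterpart of Jordan's
theorem under a lower Ricci bound is the Margulis lemma of
Kapovitch-Wilking \cite{KW}, extended to RCD spaces in \cite{DSZZ}. It
gives a nilpotent subgroup of index bounded by the dimension. These proofs
use compactness, and do not estimate the index.

For singular Calabi-Yau varieties the qualitative picture is now known.
Using the RCD structure found by Guo-Song-Sturm \cite{GSS},
Fu-Guo-Song-Wang \cite{FGSW} proved that the fundamental group of the
regular locus is almost abelian. Braun-Figueroa \cite{BF} extended this to
klt pairs with nef anti-log canonical divisor, and Fu-Song \cite{FS}
proved virtual nilpotence for log canonical pairs. None of these theorems
bounds the index. Explicit bounds for surfaces are due to
Gachet-Liu-Moraga \cite{GLM}, and \cite{BF} bounds the index of a solvable
subgroup in coregularity at most two. Here we determine the order of growth
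of the nilpotent index in all dimensions.

\bigskip

A \emph{projective Calabi-Yau variety} is a normal complex projective
variety $X$ with klt singularities and $K_X\equiv0$. By
\cite[Theorem 1.3]{FGSW}, it has a finite quasi-\'etale cover
\begin{equation}\label{eq:cover}
 A\times Y\longrightarrow X,
\end{equation}
where $A$ is an abelian variety, and $Y$ is canonical with $K_Y\sim0$,
$\widetilde q(Y)=0$ and $\pi_1(Y_{\reg})=\{1\}$. Throughout, $C$ denotes a
positive absolute constant which may change from line to line.

\begin{theorem}\label{thm:main}
If $X$ is a projective Calabi-Yau variety of dimension $n$, then
$\pi_1(X_{\reg})$ has a normal nilpotent subgroup, with finite commutator
subgroup, of index at most
\[
 (n+1)^{Cn}.
\]
For every $n\ge3$ there is such an $X$ for which every nilpotent subgroup
has index at least $(n+2)!/(2\cdot3^{n+1})$.
\end{theorem}

\begin{theorem}\label{thm:abelian}
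Suppose in addition that $\chi(Y,\cO_Y)\ne0$ in \eqref{eq:cover}, that is,
every irreducible factor of $Y$ has even dimension. Then $\pi_1(X_{\reg})$
has a normal abelian subgroup of index at most $\exp(Cn\log^2(n+1))$.
\end{theorem}

Both results rest on a metric theorem. Let $N\ge2$ be an integer and $G$ a
finite group. By a \emph{$G$-space} we mean a compact $\RCD(0,N)$ space
$(Z,d,\m)$, with $\m$ a probability measure of full support, on which $G$
acts by measure-preserving isometries. We also require an invariant open
set $Z^\circ$ of full measure on which $G$ acts freely, and on which $d$
and $\m$ are locally the distance and a constant multiple of the volume of
a smooth Riemannian metric. A closed $N$-manifold with nonnegative Ricci
curvature is a $G$-space for each of its finite isometry groups.

\begin{theorem}\label{thm:metric}
If a $G$-space exists, then the largest normal nilpotent subgroup $F(G)$
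satisfies $|G:F(G)|\le N^{CN}$.
\end{theorem}

The examples of Bru\`e-Naber-Semola \cite{BNS} show that ``nilpotent''
cannot be replaced by ``abelian'' in Theorem~\ref{thm:metric}. For
Calabi-Yau varieties, one would like an abelian subgroup of index
$(n+1)^{Cn}$ in all cases. We do not prove this.
Theorem~\ref{thm:abelian} has an extra logarithm in the exponent, and it
does not cover factors of odd dimension.

The difficulty in Theorem~\ref{thm:metric} is that $G$ may act on many
widely separated length scales, and that the short elements depend on the
base point. We use three tools. The Fisher information of the heat kernel
defines a dimension which decreases with the scale, so that all scales
share one budget $N$. The corresponding monotonicity for the Ricci flow is
due to Chow-Koirala \cite{CK}. Next, a dimension-free version of the
commutator estimate of Ambrosio-Trevisan \cite{AT} shows that the
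displacement of an isometry is concentrated near its median. Finally,
contraction along geodesics shows that the displacements are almost
constant on a set of measure $N^{-CN}$. This last step takes from
Colding-Naber \cite{CN} the use of interior points of geodesics, and from
Bru\`e-Semola \cite{BS} the idea of following a regularized distance along
a flow. The proof is completed with the classification of finite simple
groups.

Sections~\ref{sec:heat} and \ref{sec:transport} contain the analysis. In
Section~\ref{sec:counting} we bound the orders of four kinds of groups,
and in Section~\ref{sec:groups} we deduce Theorem~\ref{thm:metric}.
Theorems~\ref{thm:main} and \ref{thm:abelian} are proved in
Section~\ref{sec:CY}.

\section{Heat kernel estimates}\label{sec:heat}

Let $Z$ be a $G$-space. We call $|g|_x=d(x,gx)$ the \emph{length} of $g$
at $x$. It is subadditive, and $|qgq^{-1}|_{qx}=|g|_x$. If
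$K\trianglelefteq H\le G$, then $Z/K$ is an $H/K$-space \cite{GKMS}. Its
heat kernel is the average over $K$ of that of $Z$, and the length of a
coset is the least length of its elements. Thus our estimates apply to all
\emph{sections} $H/K$ of $G$.

We write $P_t=e^{t\Delta}$. The heat kernel $p_t$ is positive, symmetric,
Lipschitz, and smooth on $Z^\circ\times Z^\circ$. Put
$\Var_{x,t}f=P_t(f^2)(x)-(P_tf(x))^2$. We use the following standard facts
\cite{AGS,AHPT,Gigli,Jiang}:
\begin{gather}
 2t|\nabla P_tf|^2(x)\le\Var_{x,t}f\le2tP_t|\nabla f|^2(x),\label{eq:BE}\\
 \int\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,\dd\m(y)\le\frac N{2t},\qquad
 P_t\,d(o,\cdot)^2\le d(o,\cdot)^2+2Nt,\label{eq:LY}
\end{gather}
and $\|\Hess\varphi\|_2\le\|\Delta\varphi\|_2$. The first inequality in
\eqref{eq:BE} gives
\begin{equation}\label{eq:TV}
 \|p_t(x,\cdot)-p_t(x',\cdot)\|_1\le d(x,x')/\sqrt{2t}.
\end{equation}
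Balls of equal radius centered on one orbit have equal measure. Hence
Bishop-Gromov comparison gives
\begin{equation}\label{eq:pack}
 \#\{g:|g|_x\le R\}\le(1+2R/r)^N\,\#\{g:|g|_x<r\}.
\end{equation}

\subsection{The entropy of a covering}
Let $\bar Z=Z/G$, with lifted heat kernel $\bar p_t$, and set
\[
 D_Z(t)=2t\iint\frac{|\nabla_xp_t|^2}{p_t}\,\dd\m\,\dd\m,\qquad
 h_t(x)=\int p_t(x,y)\log\frac{\sum_gp_t(x,gy)}{p_t(x,y)}\,\dd\m(y).
\]
We write $h(t)=\int h_t\,\dd\m$. Note that $0\le h_t\le\log|G|$.

\begin{lemma}\label{lem:growth}
The function $D_Z$ is nonincreasing with values in $[0,N]$, and
$0\le\partial_th_t(x)\le N/2t$. For $t<T$, the quotient
$(h(T)-h(t))/\log(T/t)$ is bounded above by each of
\begin{gather}
 \tfrac12\big(D_{\bar Z}(t/e)-D_{\bar Z}(T)\big)+h(t)-h(t/e),\label{eq:first}\\
 \tfrac12\big(D_Z(t)-D_Z(eT)\big)+h(eT)-h(T).\label{eq:last}
\end{gather}
\end{lemma}
\begin{proof}
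For a tangent vector $v$ at $x\in Z^\circ$, Cauchy-Schwarz gives
\begin{equation}\label{eq:Fisher}
 I_t(x,v):=\int\frac{(\partial_vp_t)^2}{p_t}\,\dd\m(y)
 =\sup_f\frac{(\partial_vP_tf)^2}{\Var_{x,t}f}\le\frac{|v|^2}{2t}.
\end{equation}
By both inequalities in \eqref{eq:BE},
\[
 \Var_{x,t+s}f\ge\Var_{x,t}(P_sf)+2sP_t|\nabla P_sf|^2(x)
 \ge(1+s/t)\Var_{x,t}(P_sf).
\]
Thus $tI_t(x,v)$ is nonincreasing, and so is $D_Z$. The bound $D_Z\le N$
follows from \eqref{eq:LY} and the symmetry of $p_t$.

The relative entropy of $p_t(x,\cdot)$ with respect to $\bar p_t(x,\cdot)$
is $\log|G|-h_t(x)$, and it decreases along the heat flow. Moreover,
\[
 \partial_th_t(x)=\int\Big(\frac{|\nabla_yp_t|^2}{p_t}
 -\frac{|\nabla_y\bar p_t|^2}{\bar p_t}\Big)\dd\m(y)\le\frac N{2t}.
\]
By symmetry, $\dd h/\dd\log t=\phi(t):=\frac12(D_Z(t)-D_{\bar Z}(t))$. Let
$u\in[t,T]$. Monotonicity gives
\[
 \begin{aligned}
 \phi(u)&\le\phi(u')+\tfrac12\big(D_{\bar Z}(t/e)-D_{\bar Z}(T)\big)
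   &&\text{for }u'\in[t/e,t],\\
 \phi(u)&\le\phi(u')+\tfrac12\big(D_Z(t)-D_Z(eT)\big)
   &&\text{for }u'\in[T,eT].
 \end{aligned}
\]
It remains to average in $\log u$ and $\log u'$.
\end{proof}

\begin{lemma}\label{lem:count}
For every $x\in Z$ and $t>0$:
\begin{enumerate}
\item $h_t(x)\le\log\#\{g:|g|_x<r\}+12N\sqrt t/r$ whenever $r\ge4N\sqrt t$;
\item $\log\#\{g:|g|_x\le\sqrt{t/2}\}\le4h_t(x)$;
\item $\log|G|-h_t(x)\le(1+\log|G|)\max_g|g|_x/\sqrt t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $p=p_t(x,\cdot)$.

(i) Let $S=\#\{g:|g|_x<r\}$, $k(y)=\#\{g:d(x,gy)\le d(x,y)\}$ and
$\kappa=\max(1,k/S)$. Since $k(y)\le\#\{g:|g|_x\le2d(x,y)\}$,
\eqref{eq:pack} gives $\log\kappa(y)\le8Nd(x,y)^2/r^2$. By \eqref{eq:LY},
$\int p\log\kappa\le\eta:=16N^2t/r^2\le1$. For $\beta>1$ we have
$\sum_g\kappa(gy)^{-\beta}\le S(1+\frac1{\beta-1})$. Gibbs' inequality on
each orbit therefore yields
$h_t(x)\le\log S+\frac1{\beta-1}+\beta\eta$. Take $\beta=1+\eta^{-1/2}$.

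(ii) Suppose there are $b\ge1$ nontrivial such elements, and let $p'$ be
the average of $p_t(gx,\cdot)$ over them. By \eqref{eq:TV},
$\int(p-p')^+\le1/4$. So $\{p'\ge p/2\}$ has $p$-measure at least $1/2$,
and $h_t(x)\ge\frac12\log(1+b/2)\ge\frac14\log(1+b)$.

(iii) The ratio $u=p/\bar p_t(x,\cdot)$ is at most $|G|$, and
$u\log u\le(1+\log|G|)(u-1)^+$. Now use \eqref{eq:TV}.
\end{proof}

\subsection{A commutator estimate}
For $\varphi\in D(\Delta)$, let $V$ be the derivation
$\langle\nabla\varphi,\nabla\,\cdot\,\rangle$, and put
\[
 \sigma(x,y)=(V_x+V_y)\log p_s(x,y)+\Delta\varphi(y),\qquad
 \Sigma_{\varphi,s}(x)^2=\int\sigma^2p_s\,\dd\m(y).
\]

\begin{lemma}\label{lem:comm}
For all $s>0$, we have $\|\Sigma_{\varphi,s}\|_2\le8\|\Delta\varphi\|_2$.
\end{lemma}
\begin{proof}
Put $\psi=\Delta\varphi$. By \eqref{eq:Fisher},
$\|\Sigma_{\varphi,s}\|_2\le\sqrt{2/s}\,\|\nabla\varphi\|_2+\|\psi\|_2$.
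The part of $\varphi$ with eigenvalues at least $1/s$ thus contributes at
most $(1+\sqrt2)\|\psi\|_2$. We are left with a finite combination of
eigenfunctions such that $s\|\Delta\psi\|_2\le\|\psi\|_2$.

The function $\sigma p_s$ is the kernel of
$[V,P_s]=\int_0^sP_t[V,\Delta]P_{s-t}\,\dd t$. For eigenfunctions $f,g$,
put $f_t=P_{s-t}f$ and $g_t=P_tg$. Integration by parts gives
\[
 \begin{aligned}
 \int g_t[V,\Delta]f_t
 &=2\int\Hess\varphi(\nabla f_t,\nabla g_t)
   -\int\psi\big(\langle\nabla f_t,\nabla g_t\rangle+g_t\Delta f_t\big)\\
 &=2\int\Hess\varphi(\nabla f_t,\nabla g_t)
   -\tfrac12\int\psi\,(\Delta-\partial_t)(f_tg_t).
 \end{aligned}
\]
Let $(X_t)$ be the stationary diffusion with kernel $p_t$. Let $\xi_t$ and
$\eta_t$ be the gradients at $X_t$ of $\log p_t(\cdot,X_0)$ and
$\log p_{s-t}(\cdot,X_s)$. For $F=F(X_0,X_s)=g(X_0)f(X_s)$, integration in
$t$ shows that
\[
 \begin{aligned}
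 \mathbb E[F\sigma(X_0,X_s)]
 ={}&\int_0^s\mathbb E\Big[F\big(2\Hess\varphi(\xi_t,\eta_t)
      -\tfrac12\Delta\psi(X_t)\big)\Big]\dd t\\
 &+\tfrac12\mathbb E\big[F(\psi(X_s)-\psi(X_0))\big].
 \end{aligned}
\]
Given $X_t$, the vectors $\xi_t$ and $\eta_t$ are independent. By
\eqref{eq:Fisher}, their second moment matrices are at most $1/2t$ and
$1/2(s-t)$ times the identity. Hence
\[
 \mathbb E\big[\Hess\varphi(\xi_t,\eta_t)^2\big]
 \le\frac{\|\Hess\varphi\|_2^2}{4t(s-t)}.
\]
Linear combinations of such $F$ are dense, and
$\int_0^s(t(s-t))^{-1/2}\dd t=\pi$. So this part contributes at most
$(\pi+\frac32)\|\psi\|_2$.
\end{proof}

We shall measure lengths through the Hellinger affinity
\[
 w_s(g,x)=\int\sqrt{p_s(x,y)p_s(gx,y)}\,\dd\m(y)\in(0,1].
\]

\begin{lemma}\label{lem:aff}
\begin{enumerate}
\item Let $s=2R^2$. If $|g|_x\le R$, then $w_s(g,x)\ge3/4$. If
$w_s(g,x)\ge1/2$, then $|g|_x\le16\sqrt N\,R$.
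\item If $w_s(g,x)\ge1/4$, then $w_{257s}(g,x)\ge3/4$.
\item If $\varphi\circ g=\varphi$, then
$|\langle\nabla\varphi,\nabla w_s(g,\cdot)\rangle|\le\Sigma_{\varphi,s}$
almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=p_s(x,\cdot)$, $p'=p_s(gx,\cdot)$ and $w=w_s(g,x)$. Then
$1-w\le\frac12\|p-p'\|_1$, so \eqref{eq:TV} gives the first half of (i).
Splitting the integral along $B(x,|g|_x/2)$ and using \eqref{eq:LY}, we
find $w\le\sqrt{32Ns}/|g|_x$. This gives the second half.

For Lipschitz $f$, Cauchy-Schwarz and \eqref{eq:BE} give
\[
 w\,|P_sf(x)-P_sf(gx)|\le\sqrt{\Var_{x,s}f}+\sqrt{\Var_{gx,s}f}
 \le2\sqrt{2s}\operatorname{Lip}f.
\]
Take $f=P_{256s}u$ with $|u|\le1$. We obtain
$\|p_{257s}(x,\cdot)-p_{257s}(gx,\cdot)\|_1\le1/(8w)$, which proves (ii).

Finally, let $\zeta_x=\sqrt{p_s(x,\cdot)}$, so that
$w=\langle\zeta_x,\zeta_x\circ g^{-1}\rangle_{L^2}$. We have
\[
 V_x\zeta_x=\tfrac12\sigma\zeta_x-(V_y+\tfrac12\Delta\varphi)\zeta_x.
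\]
The operator $V_y+\frac12\Delta\varphi$ is skew-symmetric and commutes
with $g$, so it does not contribute to $V_xw$. This proves (iii).
\end{proof}

\section{Concentration and transport}\label{sec:transport}

In this section $A$ is an abelian subgroup of $G$. The functions
$w_s(a,\cdot)$, $a\in A$, are then Lipschitz and $A$-invariant. For a
nonempty set $E\subset A\setminus\{0\}$, put $r_E(x)=\min_{a\in E}|a|_x$.
Its \emph{median} is the least $\rho$ with $\m\{r_E\le\rho\}\ge1/2$, and
is positive.

\subsection{Concentration of lengths}

\begin{proposition}\label{prop:conc}
There is an absolute constant $C_1\ge1$ such that the following holds for
$0<\alpha<1/2$ and $\Lambda=(N/\alpha)^{C_1}$.
\begin{enumerate}
\item If $\m\{r_E\le R\}\ge\alpha$, then $\m\{r_E<\Lambda R\}\ge1-\alpha$.
In particular, $r_E$ is within a factor $\Lambda$ of its median outside a
set of measure $2\alpha$.
\item Let $(H_c)$ be proper subgroups of $A$ containing a subgroup $H_*$,
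such that any two of them intersect in $H_*$. If each $r_{A\setminus H_c}$
has median at most $R$, then
$\m\{\max_cr_{A\setminus H_c}\le\Lambda R\}\ge1-\alpha$.
\end{enumerate}
\end{proposition}
Taking $A=\langle g\rangle$, we see that (i) applies to $|g|_x$ for every
$g\in G\setminus\{1\}$.
\begin{proof}
Let $s_k=2R^2\cdot257^k$ and $W^E_k=\max_{a\in E}w_{s_k}(a,\cdot)$. Let
$\vartheta$ be $0$ below $1/4$, $1$ above $3/4$, and affine in between.
Suppose that $F$ is a product of at most two functions of the form
$\vartheta(W^E_k)$ or $1-\vartheta(W^E_k)$. Solve
$\Delta\varphi=F-\int F$, with $\varphi$ invariant under $A$. Since
$\nabla F=0$ almost everywhere on $\{F=0\}\cup\{F=1\}$,
Lemmas~\ref{lem:comm} and \ref{lem:aff}(iii) give
\[
 \Var F=-\int\langle\nabla F,\nabla\varphi\rangle
 \le32\,\m\{0<F<1\}^{1/2}(\Var F)^{1/2}.
\]
Consequently,
\begin{equation}\label{eq:korn}
 \m\{F=0\}\,\m\{F=1\}\le\Var F\le2^{10}\,\m\{0<F<1\}.
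\end{equation}

(i) Let $a_k=\m\{W^E_k\ge3/4\}$, so that $a_0\ge\alpha$. By
Lemma~\ref{lem:aff}(ii), the inequality \eqref{eq:korn} for
$F=\vartheta(W_k^E)$ gives $a_k(1-a_{k+1})\le2^{10}(a_{k+1}-a_k)$. Thus
$a_k/(1-a_k)$ grows by a factor at least $1+2^{-10}$ at each step. Hence
$a_k\ge1-\alpha$ for some $k\le C\log(1/\alpha)$, and
Lemma~\ref{lem:aff}(i) finishes the proof.

(ii) Write $W^c_k$ and $W^*_k$ for the functions attached to
$A\setminus H_c$ and $A\setminus H_*$, and set
\[
 u_k=\m\{\min_cW^c_k<3/4\},\qquad e_k=\m\{W^*_k<3/4\}.
\]
By the proof of (i), $e_k\le(1+2^{-10})^{-k}$. Consider
$F_c=\vartheta(W^*_k)(1-\vartheta(W^c_{k+1}))$, which vanishes on a set of
measure at least $1/2$. If $F_c(x)>0$, some $a\notin H_*$ has
$w_{s_{k+1}}(a,x)\ge3/4$, and necessarily $a\in H_c$. Then
$W^{c'}_{k+1}(x)\ge3/4$ for all $c'\ne c$. So the sets $\{F_c>0\}$ are
disjoint. Using Lemma~\ref{lem:aff}(ii) again, we get
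\[
 \sum_c\m\{F_c=1\}\ge u_{k+2}-e_k,\qquad
 \sum_c\m\{0<F_c<1\}\le u_{k+1}-u_{k+2}+e_k.
\]
Summing \eqref{eq:korn} over $c$ gives
$u_{k+2}\le(1+2^{-11})^{-1}u_{k+1}+e_k$. Hence $u_k$ decays exponentially
at an absolute rate, and we conclude as before.
\end{proof}

\subsection{Transport along geodesics}

\begin{proposition}\label{prop:transport}
Let $\mathcal S$ be a set of $k$ positive numbers, let $0<\eps<1$, and put
$\mu=(Nk/\eps)^{-CN}$ for a suitable $C$. For all $x$ outside a set of
measure $1/8$, the following hold.
\begin{enumerate}
\item The set $\Omega(x)$ of points $y$ with
$|w_s(a,y)-w_s(a,x)|\le\eps/2$ for all $a\in A$ and $s\in\mathcal S$ has
measure at least $\mu$.
\item Every subgroup $Q\le G$ normalizing $A$ has a subset $Q_0$ with
$|Q_0|\ge\mu|Q|$ such that $|w_s(qaq^{-1},x)-w_s(a,x)|\le\eps$ for all
$q\in Q_0$, $a\in A$ and $s\in\mathcal S$.
\end{enumerate}
\end{proposition}
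\begin{proof}
We work on $Z/A$. For each $o$ and almost every $x$, there is a unique
geodesic $\gamma^{x,o}$ from $x$ to $o$, parametrized by $[0,1]$
\cite{GRS}. By the measure contraction property, the maps
$x\mapsto\gamma^{x,o}_t$ and $o\mapsto\gamma^{x,o}_t$ push $\m$ to
measures bounded by $(1-t)^{-N}\m$ and $t^{-N}\m$, respectively.

\emph{Step 1:} Fix $o$ and put $\delta=1/(32N)$. Let $E_o$ be the set of
points at time $\delta$ on geodesics ending at $o$. Then
$\m(E_o)\ge(1-\delta)^N\ge31/32$, and geodesics from $E_o$ to $o$ stay in
$E_o$. We construct $\varphi\in D(\Delta)$ with
\[
 |\Delta\varphi|\le N/\delta,\qquad
 \varphi=u:=\tfrac12d(o,\cdot)^2\quad\text{on }E_o.
\]
This is an obstacle problem, as in Gigli-Mosconi \cite{GM}. Put
\[
 v(x)=\frac{1-\delta}2\sup_{x'}\Big(d(o,x')^2-\frac{d(x,x')^2}\delta\Big).
\]
Then $v\le u$, with equality on $E_o$. By \eqref{eq:LY}, $P_tu\le u+Nt$
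and $P_tv\ge v-Nt/\delta$. Iterating the monotone map
$f\mapsto\min(u,\max(v,P_tf))$ from $v$, we obtain a fixed point
$\varphi_t$. It lies between $v$ and $u$, and satisfies
$|P_t\varphi_t-\varphi_t|\le Nt/\delta$. A weak $L^2$ limit as $t\to0$ is
the required $\varphi$.

\emph{Step 2:} Let $\tau=\eps/(2^{15}kN^2)$, and set
\[
 \Theta(x,o)=\max_{a\in A,\,s\in\mathcal S}
 |w_s(a,\gamma^{x,o}_\tau)-w_s(a,x)|.
\]
For almost every $x\in E_o$ and almost every $t$, the velocity of
$\gamma^{x,o}$ is $-\nabla u/(1-t)=-\nabla\varphi/(1-t)$. By
Lemmas~\ref{lem:comm} and \ref{lem:aff}(iii),
\[
 \int_{E_o}\Theta(x,o)\,\dd\m(x)
 \le\sum_{s\in\mathcal S}\int_0^\tau
   \frac{\|\Sigma_{\varphi,s}\|_1}{(1-t)^{N+1}}\,\dd t
 \le\frac{16k\tau N}\delta=\frac\eps{64}.
\]
So $\Theta\le\eps/2$ outside a set of pairs of measure $1/16$. For $x$
outside a set of measure $1/8$, it follows that
$\gamma_\tau^{x,o}\in\Omega(x)$ for at least half of the points $o$. Thus
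$\m(\Omega(x))\ge\tau^N/2$, which proves (i).

\emph{Step 3:} By averaging, there is $y\in Z$ such that
$Q'=\{q\in Q:q^{-1}y\in\Omega(x)\}$ has at least $\mu|Q|$ elements. Since
$w_s(qaq^{-1},y)=w_s(a,q^{-1}y)$, the set $Q_0=q_0^{-1}Q'$ satisfies (ii)
for any $q_0\in Q'$.
\end{proof}

\section{Counting short elements}\label{sec:counting}

An $\RCD(0,N)$ space is $\RCD(0,N')$ for $N'\ge N$. So we may assume from
now on that $N$ exceeds any given absolute constant. Each proof below has
a parameter $L\ge N$, and we always put
\[
 \alpha=L^{-20},\qquad\Lambda=(N/\alpha)^{C_1}.
\]
Thus $\Lambda\ge L^{20}$ and $\log\Lambda\le C\log L$. We say that a
number $\rho$ has \emph{level} $j\in\Z$ if
$\Lambda^j\le\rho<\Lambda^{j+1}$.

\subsection{Summing over the scales}

\begin{lemma}\label{lem:sum}
Let $K_j\trianglelefteq G$ be given for at most $L^2$ integers $j$.
Suppose that, outside a set of measure $L^{-10}$, we have
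$|g|_x\ge\Lambda^{j-1}$ for all $j$ and all $g\notin K_j$. Let $n_j(x)$ be
the number of elements of $G/K_j$ of length at most $\Lambda^{j+5}$. Then
\[
 \sum_j\log n_j(x)\le CN\log L
\]
outside a set of measure $1/8$.
\end{lemma}
\begin{proof}
Let $h^j$ be the entropy of the $G/K_j$-space $Z/K_j$. All these spaces
have the same quotient $\bar Z$. Put $t_j=\Lambda^{2(j-2)}$ and
$T_j=2\Lambda^{2(j+5)}$. Off the exceptional set,
Lemma~\ref{lem:count}(i) gives $h^j_{t_j}(x)\le12N/\Lambda$. Since
$\partial_th^j_t\le N/2t$ everywhere, it follows that
$h^j(t_j)-h^j(t_j/e)\le L^{-2}$. The intervals $[t_j/e,T_j]$ have bounded
overlap, so \eqref{eq:first} yields
\[
 \sum_j\big(h^j(T_j)-h^j(t_j)\big)\le CN\log L.
\]
The increments $h^j_{T_j}(x)-h^j_{t_j}(x)$ are nonnegative. Markov's
inequality and Lemma~\ref{lem:count}(ii) complete the proof.
\end{proof}

\begin{lemma}\label{lem:rank}
If $A\simeq\F_p^k$ is a subgroup of $G$, then $k\le N^4$.
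\end{lemma}
\begin{proof}
For a proper subgroup $H$ of $A$, let $\rho(H)$ be the median of
$r_{A\setminus H}$. Apply Proposition~\ref{prop:transport}(i) to $Z/H$,
with $\mathcal S=\{2\rho(H)^2\}$ and $\eps=1/4$, at a point where
$r_{A\setminus H}\le\rho(H)$. We find a nonzero coset $a+H$ whose length
is at most $16\sqrt N\rho(H)$ on a set of measure $N^{-CN}$. By
Proposition~\ref{prop:conc}(i), its length is at most $M\rho(H)$ outside a
set of measure $N^{-4}$, where $M=N^{CN}$. Repeating this choice, we build
a complete flag $0=H_0<\dots<H_k=A$. The numbers $\rho_i=\rho(H_i)$ are
nondecreasing.

Suppose that $\rho_{i+m-1}\le M\rho_i$ with $m\le N^3$. Choose $x$ such
that $r_{A\setminus H_i}(x)\ge\rho_i$, and such that each
$H_{l+1}\setminus H_l$, $i\le l<i+m$, has an element of length at most
$M^2\rho_i$. The $2^m$ subset sums of these elements are distinct modulo
$H_i$. By \eqref{eq:pack} we get $2^m\le(1+2mM^2)^N$, so
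$m\le CN^2\log N$.

On the other hand, take $u\le N^2$ of the $\rho_i$ with mutual ratios
larger than $M$, and let $L=N$. Their levels $j$ are distinct. By
Proposition~\ref{prop:conc}(i), Lemma~\ref{lem:sum} applies to the group
$A$ with $K_j=H_i$, and $n_j\ge2$ for all $j$ at most points. Hence
$u\le CN\log N$. Altogether $k\le CN^3\log^2N\le N^4$.
\end{proof}

The next two proofs use the following construction. Let
$A=\bigoplus_{i\le\ell}A_i$ be an abelian subgroup of $G$ with
$\ell\le L$, let $0\ne B_i\le A_i$, and put $B=\bigoplus B_i$. We write
$a_i$ for the components of $a$. Let $\rho_i$ be the median of
$r_i(x)=\min\{|b|_x:b\in B,\ b_i\ne0\}$, and let $J_j$ be the set of $i$
for which $\rho_i$ has level $j$. We only consider nonempty $J_j$. Apply
Lemma~\ref{lem:sum} to $B$ with $K_j=\bigoplus_{i\notin J_j}B_i$. Together
with Propositions~\ref{prop:conc} and \ref{prop:transport}, it shows that
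all $x$ in a set of measure at least $1/2$ have three properties:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Lambda^{j-1}\le r_i(x)\le\Lambda^{j+2}$ for $i\in J_j$;
\item $\prod_jn_j(x)\le L^{CN}$;
\item every $Q$ normalizing $A$ has a subset $Q_0$ with
$|Q_0|\ge L^{-CN}|Q|$, whose elements change $w_s(a,x)$ by at most
$1/(8L^2)$ for all $a\in A$ and all
$s\in\{2\Lambda^{2(j+3)},2\Lambda^{2(j+4)}\}$.
\end{enumerate}
Write $q\cdot a=qaq^{-1}$. By (c) and Lemma~\ref{lem:aff}(i),
\begin{equation}\label{eq:short}
 |a|_x\le\Lambda^{j+4},\ q\in Q_0\quad\Longrightarrow\quad
 |q\cdot a|_x\le\tfrac12\Lambda^{j+5}.
\end{equation}

\subsection{Actions on abelian subgroups}

\begin{proposition}\label{prop:nilp}
Let $Q\le G$ normalize an abelian subgroup $A=\bigoplus A_i$, where each
$A_i$ is an irreducible $\F_{p_i}Q$-module. If the image $\bar Q$ of $Q$
in $\Aut(A)$ is nilpotent, then $|\bar Q|\le N^{CN}$.
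\end{proposition}
\begin{proof}
After discarding summands, we may assume $\ell\le\log_2|\bar Q|$. Take
$B=A$ and $L=N^4+\ell$, so that $\dim A_i\le L$ by Lemma~\ref{lem:rank}.
It suffices to prove $|\bar Q|\le L^{CN}$.

\emph{Step 1:} The image of $Q$ on $A_i$ is a nilpotent $p_i'$-group, so
it is monomial over $\overline\F_{p_i}$. Choose a basis $(\lambda_b)$ of
$\operatorname{Hom}(A_i,\overline\F_{p_i})$ which $Q$ permutes up to
scalars.

If $H$ is a hyperplane in $A_i$, then by irreducibility at most $L$
conjugates of $H$ intersect in zero. The functions $\min\{|a|_x:a_i\notin
q\cdot H\}$ all have the same distribution. Hence each is at most $\rho_i$
on a set of measure $1/(2L)$, and has median at most $\Lambda\rho_i$. The
same bound then holds for every proper subgroup $H$.

For $b\ne b'$, apply Proposition~\ref{prop:conc}(ii) to the preimages in
$A$ of the subgroups $\ker(\lambda_{b'}-c\lambda_b)$,
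$c\in\overline\F_{p_i}$. There are at most $L^3$ triples $(i,b,b')$. So we
can choose $x$ satisfying (a)-(c) and the following condition: for
$i\in J_j$, the $\lambda_b$ are nonzero and pairwise nonproportional on
the subgroup generated by $\{a_i:|a|_x\le\Lambda^{j+3}\}$.

\emph{Step 2:} For $i\in J_j$, let $W_i(\theta)$ be generated by the $a_i$
with $w_{2\Lambda^{2(j+3)}}(a,x)\ge\theta$. Since $\sum\dim A_i\le L^2$,
there is $\theta\in[1/2,3/4]$ such that
$W_i:=W_i(\theta)=W_i(\theta-1/(8L^2))$ for all $i$. By (c), the group
$Q_1=\langle Q_0\rangle$ preserves each $W_i$, and $|Q:Q_1|\le L^{CN}$. By
Step 1, an element of $Q_1$ that is trivial on $W_i$ fixes every
$\lambda_b$, and is therefore trivial on $A_i$.

The space $W_i$ has a basis of components of elements of length at most
$16\sqrt N\Lambda^{j+3}$. We claim that there are three combinations of
this basis, with coefficients in $\{0,\dots,L^2\}$, whose common
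stabilizer in $Q_1$ is trivial on $A_i$. If $p_i\le L^2$, all of $W_i$ is
available. The claim is then Seress' theorem \cite{Seress} that a solvable
completely reducible linear group over a finite field has a base of size
at most three. If $p_i>L^2$, choose $v,v'$ with all $\lambda_b(v)$ nonzero
and
\[
 \lambda_b(v)\lambda_{b'}(v')\ne\lambda_b(v')\lambda_{b'}(v)\qquad(b\ne b').
\]
This is possible, since we must avoid the zeros of a nonzero polynomial of
degree at most $L^2$ in each coefficient. An element fixing $v$ and $v'$
fixes every $\lambda_b$. The claim follows.

\emph{Step 3:} Let $Q^{(i)}$ be the kernel of $Q_1$ on
$A_1\oplus\dots\oplus A_i$. By Step 2, for $i\in J_j$ there is
$b^{(i)}\in A$ of length at most $16L^3\sqrt N\Lambda^{j+3}$ such that
\[
 |Q^{(i-1)}\cdot b^{(i)}_i|\ge|Q^{(i-1)}:Q^{(i)}|^{1/3}.
\]
Choose $\eps_i\in\{0,1\}$ independently and uniformly, and put
$z^j=\sum_{i\in J_j}\eps_ib^{(i)}$. Then $|z^j|_x\le\Lambda^{j+4}$. Define
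$z\in A$ by $z_i=z^j_i$ for $i\in J_j$. Changing $\eps_i$ changes $z_i$ by
$\pm b^{(i)}_i$, and the logarithm of the size of an orbit is subadditive.
Therefore
\[
 \mathbb E\log|Q_1\cdot z|\ge\sum_i\mathbb E\log|Q^{(i-1)}\cdot z_i|
 \ge\tfrac16\log|Q_1:Q^{(\ell)}|.
\]
But \eqref{eq:short} gives $|Q_0\cdot z|\le\prod_jn_j(x)$. Hence
$|Q_1\cdot z|\le|Q_0\cdot z|\,|Q_1|/|Q_0|\le L^{CN}$, and
$|\bar Q|\le L^{CN}$ follows.
\end{proof}

\begin{proposition}\label{prop:matrix}
Suppose that $G$ contains a direct product $\prod_{i\le\ell}A_iQ_i$. Here
$A_i$ is the additive group of $2m_i\times2m_i$ matrices over $\F_{q_i}$,
with $m_i\ge2$, and $Q_i$ acts on it as the group of all left and right
multiplications by invertible matrices. Then
$\prod_iq_i^{m_i^2}\le N^{CN}$.
\end{proposition}
\begin{proof}
Take $L=N+\ell$. Identify $A_i$ with the $\F_{q_i}$-linear endomorphisms
of $\F_{q_i^{2m_i}}$. Let $B_i$ consist of the maps
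$y\mapsto\sum_{k<m_i}c_ky^{q_i^k}$; this is a Gabidulin code
\cite{Gabidulin}. It has index $q_i^{2m_i^2}$, and its nonzero elements
have rank greater than $m_i$. There are at least $q^{r(4m-r)}/4$ matrices
of size $2m$ and rank $r$ over $\F_q$. Hence
\begin{equation}\label{eq:code}
 |Q_i\cdot b|\ge q_i^{m_i^2/2}\,|A_i:B_i|\qquad(0\ne b\in B_i).
\end{equation}

Fix $x$ satisfying (a)-(c). For $i\in J_j$, choose $b^{(i)}\in B$ of
length at most $\Lambda^{j+2}$ with $b^{(i)}_i\ne0$. By (a), its
components of level at least $j+4$ vanish. Give $i$ the weight
$m_i^2\log q_i$. Keep only the levels in one residue class modulo $4$
carrying at least a quarter of the weight, and let $Q$ be the product of
the corresponding $Q_i$. For each remaining $j$, a random choice provides
a subset sum $z^j$ of the $b^{(i)}$, $i\in J_j$, such that
$S_j=\{i\in J_j:z^j_i\ne0\}$ carries at least half of the weight of $J_j$.

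Let $Q_{J_j}=\prod_{i\in J_j}Q_i$. Consider the sets of elements of $Q_0$
which agree at all levels below $j$, and let $f_j$ be the largest size of
the projection of such a set to $Q_{J_j}$. Then $|Q_0|\le\prod_jf_j$. As
$q$ runs over a set realizing $f_j$, the elements $q\cdot z^j$ agree
outside $S_j$, and they take at least
\[
 \frac{f_j}{|Q_{J_j}|}\prod_{i\in S_j}|Q_i\cdot z^j_i|
\]
values. They meet at most $\prod_{i\in S_j}|A_i:B_i|$ cosets of $B$.
Differences within one coset lie in $\bigoplus_{i\in J_j}B_i$, and have
length at most $\Lambda^{j+5}$ by \eqref{eq:short}. Thus \eqref{eq:code}
gives
\[
 n_j(x)\ge\frac{f_j}{|Q_{J_j}|}\prod_{i\in S_j}q_i^{m_i^2/2}.
\]
Multiplying over $j$, we obtain $\sum_im_i^2\log q_i\le CN\log(N+\ell)$.
The left side is at least $\ell$, so the result follows.
\end{proof}

\subsection{Nonabelian simple factors}

\begin{proposition}\label{prop:alt}
If $G=\prod_i\Alt(m_i)$ with all $m_i\ge12$, then $|G|\le N^{CN}$.
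\end{proposition}
\begin{proof}
Take $L=N+\sum m_i$. The $3$-cycles of the $i$th factor are conjugate, so
their lengths have a common median $\rho_i$. Let $J_j$ be the set of $i$
with $\rho_i$ of level $j$, and let $G_j=\prod_{i\in J_j}\Alt(m_i)$.
Outside a set of measure $2L^3\alpha$, the $3$-cycles of each $G_j$ have
lengths in $[\Lambda^{j-1},\Lambda^{j+2}]$. Let $x$ be such a point. All
elements of $G_j$ then have length at most $\Lambda^{j+3}$.

We bound $S=\{g\in G_j:|g|_x<\Lambda^{j-1}/8\}$ by Bochert's argument
\cite[Section 3.3]{DM}. Let $I$ be a maximal set of letters supporting no
nontrivial element of $S^{-1}S$. Suppose that its complement supports such
an element $g$, and let $\omega$ be moved by $g$. Some $g'\in S^{-1}S$ is
supported in $I\cup\{\omega\}$ and moves $\omega$. Then $[g,g']$ is a
$3$-cycle of length less than $\Lambda^{j-1}$, a contradiction. So $S$
meets each left coset of $\Sym(I)\cap\prod\Sym(m_i)$ at most once, and the
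same holds for the complement of $I$. Taking the geometric mean of the two
resulting bounds, we find
\[
 \log|G_j|-\log|S|\ge
 \nu_j:=\sum_{i\in J_j}\log\big(\lfloor m_i/2\rfloor!/2\big)\ge5.
\]

Let $h^j$ be the entropy of $Z$ as a $G_j$-space, and put
$t_j=\Lambda^{2(j-2)}$ and $T_j=\Lambda^{2(j+4)}$. At the points $x$
above, Lemma~\ref{lem:count} gives
\[
 h^j_{t_j}(x)\le\log|S|+1,\qquad h^j_{T_j}(x)\ge\log|G_j|-L^{-2}.
\]
Hence $h^j(T_j)-h^j(t_j)\ge\nu_j/2$ and $h^j(eT_j)-h^j(T_j)\le1/L$. Now
sum \eqref{eq:last} over $j$. The function $D_Z$ does not depend on $j$,
and the intervals $[t_j,eT_j]$ have bounded overlap. We obtain
$\log|G|\le C\sum_j\nu_j\le CN\log L$. As $\sum m_i\le\log|G|$, the result
follows.
\end{proof}

\begin{proposition}\label{prop:small}
Let $L\ge N$, and suppose that $G$ embeds in a product of at most $L$
groups of order at most $L$. Then the orders of the nonabelian composition
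factors of $G$ have product at most $L^{CN}$.
\end{proposition}
\begin{proof}
Let $M_1,\dots,M_v$ be the nonabelian factors of a chief series, from the
bottom up, so that $v\le L^2$. Let $G_i$ be the centralizer of $M_i$, and
put $G_{v+1}=G$. A normal subgroup not contained in $G_i$ induces all
inner automorphisms of $M_i$. Since $M_i$ is perfect, the intersection of
two such subgroups is again of this kind. Therefore the kernel of one of
the given projections lies in $G_i$, and $|G:G_i|\le L$.

Let $\rho_i$ be the least median length of a nontrivial element of
$G/G_i$, acting on $Z/G_i$. Fix $i'>i$. This element has at most $L$ lifts
to $G/(G_i\cap G_{i'})$. One of them has length at most $\rho_i$ on a set
of measure $1/(2L)$, hence at most $\Lambda\rho_i$ outside a set of
measure $\alpha$. The same is true of each of its conjugates. Discarding a
set of measure $L^{-10}$ in total, we may assume that all elements of its
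normal closure have length at most $L^2\Lambda\rho_i$. We may also assume
that all $g\notin G_i$ have length at least $\rho_i/\Lambda$.

Both this normal closure and $G_{i'}$ induce all inner automorphisms of
$M_i$, and hence so does their intersection. Thus every inner automorphism
of $M_i$ is induced by an element of $G_{i'}$ of length at most
$L^2\Lambda\rho_i$. Every element of $M_i$ is a commutator \cite{LOST}.
Taking iterated commutators of depth $\lceil\log_2v\rceil$, we can
therefore induce every inner automorphism by an element of
$\bigcap_{i'>i}G_{i'}$ of length at most $4v^2L^2\Lambda\rho_i$. Fix one
such element for each inner automorphism.

Let $J_j$ be the set of $i$ with $\rho_i$ of level $j$, and put
$K_j=\bigcap_{i\in J_j}G_i$. Multiply one chosen element for each
$i\in J_j$, in increasing order of $i$. The products have length at most
$\Lambda^{j+5}$. They are distinct modulo $K_j$, since the factors can be
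recovered one at a time, starting from the largest $i$. Hence
$n_j(x)\ge\prod_{i\in J_j}|M_i|$, and Lemma~\ref{lem:sum} applies.
\end{proof}

\section{Finite isometry groups}\label{sec:groups}

Suppose that a $G$-space exists. Recall that the results of
Section~\ref{sec:counting} apply to every section of $G$.

\begin{lemma}\label{lem:simple}
A section of $G$ which is a direct product of nonabelian simple groups
$T_i$ has order at most $N^{CN}$.
\end{lemma}
\begin{proof}
We treat the factors by type, using the classification \cite{GLS}.

Each $T_i$ contains a minimal non-nilpotent subgroup. By Schmidt's
theorem, this subgroup has a quotient in which a cyclic group acts
nontrivially and irreducibly on an elementary abelian normal subgroup.
Proposition~\ref{prop:nilp}, applied to the product of these sections,
shows that there are at most $CN\log N$ factors. This settles all factors
of bounded order. The remaining alternating factors are covered by
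Proposition~\ref{prop:alt}.

A group of Lie type over $\F_q$ of rank at most $8$ has order at most
$q^C$. For large $q$, it has a section $\mathrm{PSL}_2(q)$ or
$\mathrm{Sz}(q)$. A Borel subgroup of this section provides a cyclic group
of order at least $(q-1)/2$ acting faithfully and irreducibly on $\F_q$.
So Proposition~\ref{prop:nilp} covers these factors.

A group of Lie type of rank $r\ge9$ is classical. It has order at most
$q^{Cr^2}$, and contains a central quotient of $\mathrm{SL}_r(q)$. Put
$m=\lfloor(r-1)/4\rfloor$. Block upper triangular matrices, with diagonal
blocks of sizes $2m$, $2m$ and $r-4m$, give a subgroup as in
Proposition~\ref{prop:matrix}. That proposition covers the last case.
\end{proof}

\begin{lemma}\label{lem:perm}
If a section $\Pi$ of $G$ is a permutation group of degree
$\ell\le CN\log N$, then $|\Pi|\le N^{CN}$.
\end{lemma}
\begin{proof}
We first note that the orders of the abelian composition factors of a
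finite group have product at most the order of some solvable subgroup.
This follows by induction. Factor out a minimal normal subgroup if it is
abelian, and otherwise pass to the normalizer of one of its nontrivial
Sylow subgroups. By Dixon's bound \cite[Section 5.8]{DM}, the product is
thus at most $3^{\ell-1}$ for a permutation group of degree $\ell$.

Let $b=\lfloor\log N/\log\log N\rfloor$, so that $b!\le N$. In each orbit
choose a maximal block of size at most $b$. If it is not the whole orbit,
choose also a minimal block properly containing it. Their translates form
systems $\mathcal P$ and $\mathcal P'$, with $|\mathcal P'|\le\ell/b$. Let
$\Pi_0\le\Pi_1$ be the kernels of the actions on these systems. By the
first paragraph and Proposition~\ref{prop:small} with $L=N^2$, we have
$|\Pi_0|\le N^{CN}$.

The stabilizer of a member of $\mathcal P'$ acts primitively on the $m$
members of $\mathcal P$ inside it. By Praeger-Saxl \cite{PS}, this
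primitive group has order at most $4^m$, unless $m\ge5$ and it contains
$\Alt(m)$. Consider the subgroup of $\Pi_1/\Pi_0$ which is trivial on the
blocks of the first kind and even on the others. It has index at most
$8^\ell$, and is normal in $\Pi/\Pi_0$. So it is a subdirect product of
simple alternating groups, and hence a direct product of such groups.
Lemma~\ref{lem:simple} now gives $|\Pi_1|\le N^{CN}$.

The quotient $\Pi/\Pi_1$ has degree at most $\ell/b$. Repeating the
argument once, we reach degree at most $\ell/b^2\le N$, where the order is
at most $N!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Let $R$ be the solvable radical of $G$, so that $F(G)=F(R)$. Put
$Q=F(R/F(R))$. By Gasch\"utz's theorem, $F(R)/\Phi(R)$ is a faithful
completely reducible $R/F(R)$-module, where $\Phi(R)$ is the Frattini
subgroup. It remains completely reducible under the normal subgroup $Q$.
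Proposition~\ref{prop:nilp}, applied to $R/\Phi(R)$, gives
$|Q|\le N^{CN}$. The P\'alfy-Wolf theorem \cite[Theorem 3.5]{MW} implies
that $|H:F(H)|\le|F(H)|^{9/4}$ for solvable $H$. With $H=R/F(R)$, we get
$|R:F(R)|\le N^{CN}$.

The group $G/R$ acts faithfully on its socle $T_1\times\dots\times T_\ell$,
a product of nonabelian simple groups. By Lemma~\ref{lem:simple},
$\prod|T_i|\le N^{CN}$, and in particular $\ell\le CN\log N$. Each $T_i$
is generated by two elements, so $|\Aut(T_i)|\le|T_i|^2$. The kernel of
the action of $G/R$ on the set of factors thus has order at most $N^{CN}$.
By Lemma~\ref{lem:perm}, so does the image.
\end{proof}

\section{The fundamental group of the regular locus}\label{sec:CY}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Gamma=\pi_1(X_{\reg})$ and $q=\dim A$ in \eqref{eq:cover}. Since
$\pi_1(Y_{\reg})$ is trivial, we can replace $A$ by an isogenous variety
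and assume that the cover is Galois. We have $q(Y)=0$ and
$H^0(Y,T_Y)=0$ by \cite[Section 3.1]{FGSW}. Hence $A\times Y\to A$ is the
Albanese map, and $\Aut(Y)$ is discrete. It follows that every
automorphism of $A\times Y$ is a product of automorphisms of the factors.
The group $\Gamma$ consists of the lifts of the Galois group to
$\C^q\times Y$. We obtain an embedding
\begin{equation}\label{eq:embed}
 \Gamma\hookrightarrow\operatorname{Aff}(\C^q)\times K,
\end{equation}
where $K\le\Aut(Y)$ is finite. The linear parts form a finite subgroup of
$\mathrm{GL}_{2q}(\Z)$, whose order is at most $(q+1)^{Cq}$ by Minkowski's
bound.

If $Y$ is not a point, choose a $K$-invariant ample class. Its singular
Ricci-flat metric \cite{EGZ} is $K$-invariant by uniqueness. By
\cite[Theorem 1.1 and its corollaries]{GSS}, the metric completion of
$Y_{\reg}$ is a compact $\RCD(0,2\dim Y)$ space homeomorphic to $Y$. It is
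a $K$-space, since the action on $Y_{\reg}$ is free outside a proper
analytic subset. Theorem~\ref{thm:metric} gives $|K:F(K)|\le(n+1)^{Cn}$.

The elements of $\Gamma$ which act on $\C^q$ by translations and on $Y$
through $F(K)$ form a normal subgroup of index at most $(n+1)^{Cn}$. By
\eqref{eq:embed}, it is nilpotent, and its commutator subgroup embeds in
$K$.

For the lower bound, let $Y\subset\mathbb P^{n+1}$ be the Fermat
hypersurface of degree $n+2$, with $n\ge3$. The simple group $\Alt(n+2)$
preserves the holomorphic volume form, so it acts freely in codimension
one. The quotient $X$ is a projective Calabi-Yau variety with
$\pi_1(X_{\reg})=\Alt(n+2)$. By Dixon's bound, its nilpotent subgroups
have order at most $3^{n+1}$. \qed

\subsection{Abelian subgroups}
The use of Euler characteristics to bound $p$-groups of automorphisms goes
back to Haution \cite{Haution1} and Koll\'ar-Zhuang \cite{KZ}; see also
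\cite{Haution2}. The interpolation below is close to the bound on Amitsur
periods of Duncan-Sharma \cite{DS}.

\begin{lemma}\label{lem:pgroup}
Let $W$ be an $n$-dimensional projective variety with rational
singularities. Suppose that $H^i(W,\cO_W)=0$ for odd $i$, and that
$\chi(W,\cO_W)\le n+1$. Then every finite nilpotent subgroup of $\Aut(W)$
has an abelian subgroup of index at most $\exp(Cn\log^2(n+1))$.
\end{lemma}
\begin{proof}
Let $P$ be a Sylow $p$-subgroup. Put $c=\lfloor3n/(p-1)\rfloor$ if
$p\le n+1$, and $c=0$ otherwise.

\emph{Step 1:} We show that a nontrivial section $S=P_1/P_2$ with cyclic
center has a faithful irreducible representation of degree at most $p^c$.
Let $p^k$ be the least degree of such a representation, and let $S_0$ be
the central subgroup of order $p$. Put $W'=(W/P_2)/S_0$. A nontrivial
$S_0$-eigensheaf of the direct image of $\cO_{W/P_2}$ is an
$S$-equivariant sheaf of rank one on $W'$. On a suitable equivariant
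resolution of $W'$, its pullback modulo torsion is a line bundle $M$.

The polynomial $f(j)=\chi(M^j)$ has degree at most $n$. Since $W'$ has
rational singularities, the hypotheses give $1\le f(0)\le n+1$. If
$p\nmid j$, every irreducible constituent of $H^i(M^j)$ is nontrivial on
$S_0$, and is therefore faithful. Thus $p^k$ divides $f(j)$. Interpolate
$f(0)$ from the first $n+1$ positive integers prime to $p$. The
denominators in Lagrange's formula divide $(n+\lfloor n/(p-1)\rfloor)!$.
Hence
\[
 k\le v_p(f(0))+v_p\big((n+\lfloor n/(p-1)\rfloor)!\big)\le c.
\]

\emph{Step 2:} Suppose that $S$ is moreover metabelian, and let $D$ be a
maximal abelian subgroup containing $[S,S]$. Let $\lambda$ be a character
of $D$ occurring in a faithful irreducible representation. If $g$ fixes
$\lambda$, then $[g,D]$ is a normal subgroup of $S$ inside $\ker\lambda$.
It is therefore trivial, and $g\in D$. So all faithful irreducible
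representations of $S$ have degree $|S:D|$.

By Step 1, every irreducible character of a metabelian section of $P$ thus
has degree at most $p^c$. By \cite[Theorem 12.26]{Isaacs}, such a section
has an abelian subgroup of index at most $p^{4c}$. Induction on the
derived length $\delta$ now gives an abelian subgroup of $P$ of index at
most $p^{4c\delta}$. Indeed, one applies the inductive hypothesis modulo
the last nontrivial term of the derived series, and takes the preimage,
which is metabelian.

\emph{Step 3:} By Step 1, $P$ embeds in a product of monomial $p$-groups
of degree at most $p^c$. Hence $\delta\le c+1$, and $P$ is abelian when
$p>n+1$. The Chermak-Delgado theorem says that a finite group with an
abelian subgroup of index $J$ has a characteristic abelian subgroup of
index at most $J^2$. So $P$ has a normal abelian subgroup of index at most
$p^{8c(c+1)}$. A nontrivial group of order $p^e$ has derived length at
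most $1+\log_2e$, and therefore $\delta\le C\log(n+1)$. The lemma follows
from Step 2 and the estimate
$\sum_{p\le n+1}\frac{\log p}{p-1}\le C\log(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
The variety $Y$ has no nontrivial quasi-\'etale covers. By \cite{GGK,HP},
it is a product of irreducible Calabi-Yau and irreducible holomorphic
symplectic varieties $Y_i$. These correspond to the irreducible summands
of the holonomy representation, so the isometry group $K$ permutes them.
If $Y_i$ has dimension $n_i$, then $\chi(Y_i,\cO)$ is $1+(-1)^{n_i}$ in
the first case and $1+n_i/2$ in the second. Thus $\chi(Y,\cO_Y)\ne0$ if
and only if all $n_i$ are even, and then each $Y_i$ satisfies the
hypotheses of Lemma~\ref{lem:pgroup}.

A subgroup of $F(K)$ of index at most $n!$ preserves every factor, and so
embeds in $\prod\Aut(Y_i)$. Applying Lemma~\ref{lem:pgroup} to its
projections, we obtain an abelian subgroup of $K$ of index at most
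$\exp(Cn\log^2(n+1))$. By the Chermak-Delgado theorem we may take it to be
normal. In view of \eqref{eq:embed}, the elements of $\Gamma$ which act by
translations on $\C^q$ and through this subgroup on $Y$ form the required
normal abelian subgroup.
\end{proof}

\end{document}
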